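\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theorembodyfont{\normalfont}
\newtheorem{definition}{Definition}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\sB}{{\sf B}}
\newcommand{\sT}{{\sf T}}
\newcommand{\sU}{{\sf U}}
\newcommand{\sV}{{\sf V}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\LA}{\langle}
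\newcommand{\RA}{\rangle}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1)} }

\begin{document}
\title{On the Smooth Integrability of the $N$--Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A chaotic Hamiltonian flow can have a complete set of smooth integrals, as the
$n$-centre problem does at high energies.

We ask the same question for the Newtonian $N$--body problem in space and show:
For all $N\geq3$ and all positive masses, no surface of negative energy carries a
complete set of commuting $C^\infty$ integrals that are independent almost
everywhere. For three bodies such a set exists if and only if the energy is
nonnegative.
\end{abstract}

\section{Introduction}

Knauf and Taimanov \cite{KT} found that at high energies the problem of several fixed
centres is integrable by smooth functions, even where it has positive topological
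entropy and is not analytically integrable. So neither chaos nor the lack of analytic
integrals decides whether a system is Liouville integrable in the usual, smooth sense.
This reopens the question for the $N$--body problem itself.

We consider $N\geq 3$ bodies in $\bR^3$ with masses $m_0,\ldots,m_{N-1}>0$ and
Hamiltonian function
\[H=\sum_i\frac{|\vec p_i|^2}{2m_i}-U,\qquad U=\sum_{i<j}\frac{m_im_j}{|\vec q_i-\vec q_j|}.\]
The centre of mass rests at the origin, so that the collision-free phase space has
dimension $2(n+1)$, where from now on
\[n:=3N-4.\]
As in \cite{KT}, the energy surface $\Sigma_E:=H^{-1}(E)$ is called {\em smoothly
integrable} if there are integrals $f_1,\ldots,f_n\in C^\infty(\Sigma_E)$ in involution
whose differentials are independent outside a set of measure zero. (The Poisson bracket
of two integrals on $\Sigma_E$ does not depend on their extensions.) We do not require
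the $f_i$ to be rotation invariant.

The state of knowledge is as follows.
\begin{itemize}
\item
Bruns \cite{Br} excluded new algebraic integrals, and Poincar\'e \cite{Po} those
depending analytically on a small mass parameter.
\item
The planar problem is not integrable by complex meromorphic functions, see Tsygvintsev
\cite{Ts}, Combot \cite{Co}, and Maciejewski, Przybylska and Combot \cite{MPC}.
\item
The planar three-body problem has chaotic hyperbolic sets unless all masses are equal,
a case not treated in \cite{GMPS}. For the secular part of the spatial problem, F\'ejoz
and Guardia \cite{FG} proved the splitting of a separatrix. The sets so obtained have
measure zero, like those in \cite{KT}.
\item
On the open set where all bodies escape from each other, the asymptotic velocities form
a complete set of smooth commuting integrals \cite{FKM}.
\item
Invariant tori fill a set of positive measure, see \cite{Fe,CP2} for small masses, Zhao
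\cite{Zh} for the lunar three-body problem, and Qin and Li \cite{QL} for all $N$ and
all masses. On a Cantor family of KAM tori a flow is integrable in the sense of Whitney
\cite{P1}.
\end{itemize}
None of these results obstructs smooth integrals. We prove that

{\sl
\begin{itemize}
\item
for $N=3$ and all masses, every $\Sigma_E$ with $E\geq0$ is smoothly integrable
({\bf Thm.~\ref{thm:pos}}),
\item
for all $N\geq3$ and all masses, no $\Sigma_E$ with $E<0$ is smoothly integrable
({\bf Thm.~\ref{thm:neg}}).
\end{itemize}}

The first statement is an easy analogue of \cite{KT}. The second is the main result. It
excludes, in particular, real-analytic Liouville integrability.

Poincar\'e's argument needs integrals for a whole range of a small parameter. Here the
masses are fixed, and integrals are only assumed to exist in an arbitrarily thin
neighbourhood of one KAM torus. The link is a zero--one law (Sect.~3): if a resonance
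is filled with invariant tori for a set of frequencies of positive measure, then it is
so for all its Diophantine frequencies. This lets us follow a resonance through phase
space to infinity, where the ratios of the orbital sizes act as a small parameter.
There the resonances are shown to be broken (Sect.~4).

Several ideas are borrowed. Continuation of KAM curves through complex frequencies, on
the sawtooth domains used below, is due to Carminati, Marmi and Sauzin \cite{CMS}. A
dichotomy for periodic tori in families of twist maps was proved by Arnaud, Massetti
and Sorrentino \cite{AMS}; our twist is not assumed definite, and we have no external
parameter. The Newton step adapts \cite{LGJV}, and the principle that a scheme
converges once its obstructions vanish goes back to R\"ussmann \cite{Ru}. For
resonances accumulating at a split separatrix see Kozlov \cite{Kz}.

We do not treat the planar problem. Nor do we exclude a single additional smooth
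integral, or integrals that are merely independent on an open dense set.

\section{Known Facts about Hierarchical Motion}

Let the Jacobi vector $\vec r_j$ point from the centre of mass of the bodies
$0,\ldots,j-1$ to the body $j$. Then
\begin{equation}\label{H}
H=\sum_{j=1}^{N-1}H_j+\sum_{j=2}^{N-1}V_j,\qquad
V_j=-m_j\sum_{l\geq2}\sum_{i<j}\frac{m_i|\vec d_i|^l}{|\vec r_j|^{l+1}}
P_l\big(\cos\angle(\vec d_i,\vec r_j)\big).
\end{equation}
Here $\vec d_i$ is the position of body $i$ relative to that centre of mass, and
$H_j=-{\rm const}/L_j^2$ is the Kepler Hamiltonian of $\vec r_j$. Its ellipse has
semi-major axis proportional to $L_j^2$, eccentricity $e_j$, mean anomaly $\ell_j$ and
angular momentum $\vec G_j$. We set $G_j:=|\vec G_j|$ and
$C_j:=|\vec G_1+\ldots+\vec G_j|$.

Deprit's canonical coordinates \cite{De,CP1} consist of the pairs $(\ell_j,L_j)$,
$(\gamma_j,G_j)$ and, for $j\geq2$, $(\alpha_j,C_j)$. One further pair fixes the
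direction of the total angular momentum. As $H$ depends on neither of its two members,
we omit it until Sect.~6, and $n$ degrees of freedom remain. For $j\geq2$ we put
\[\Theta_j:=C_j-G_j,\qquad \Omega_j:=-\gamma_j,\qquad \varpi_j:=\alpha_j+\gamma_j,\]
and call the canonical pairs $(\ell_j,L_j)$, $(\Omega_j,\Theta_j)$, $(\varpi_j,C_j)$
the variables of {\em level} $j$. For $j=1$ we set $\varpi_1:=\gamma_1$ and
$\Theta_1:=0$. With $\vec r_j^{\,0}$ the position in the frame of the ellipse,
\begin{equation}\label{pos}
\vec r_j={\sf R}_{N-1}\cdots{\sf R}_{j+1}\,R_z(\alpha_j)R_x(-\iota_j')R_z(\gamma_j)\,
\vec r_j^{\,0},\qquad {\sf R}_j:=R_z(\alpha_j)R_x(\iota_j),
\end{equation}
where $\alpha_1=\iota_1'=0$ and
\[\cos\iota_j=\frac{\Theta_j}{C_{j-1}}+\frac{C_{j-1}^2-\Theta_j^2}{2C_{j-1}C_j},\qquad
\sin\iota_j'=\frac{C_{j-1}}{G_j}\sin\iota_j.\]
The function $V_j$ depends only on the levels $\leq j$, and not on $\varpi_j$.

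For a vector $\vec r$ we write ${\sf r}:=r_x+ir_y$, and we use the harmonic polynomials
\[Y_2:=3r_z^2-|\vec r|^2,\qquad Y_3:={\sf r}\,(5r_z^2-|\vec r|^2),\qquad
Y_4:={\sf r}^2(7r_z^2-|\vec r|^2).\]
Two averages will be needed.
\begin{itemize}
\item[(A)]
In terms of the true anomaly $\upsilon$, the measure $d\ell_j/|\vec r_j|^{l+1}$ is
proportional to $(1+e_j\cos\upsilon)^{l-1}d\upsilon$. So the $\ell_j$--average of the
$l$-th term of $V_j$ contains only the harmonics $e^{im\Omega_j}$ with $|m|\leq l-2$
and $m\equiv l$ mod 2. For $l\leq4$ and $e_j\neq0$ the harmonic $m=l-2$ is a nonzero
multiple of $\sum_im_iY_l(\vec d_i)$, in the frame of the $j$-th ellipse.
\item[(B)]
An ellipse with semi-major axis $1$ is given by its eccentricity vector $\vec e$ and by
$\vec\jmath:=\vec G/L$. These pairs form a symplectic manifold $\cS\cong S^2\times S^2$.
If $\vec\xi\in\bC^3$ has $\vec\xi\cdot\vec\xi=0$, and ${\cal E}:=\vec\xi\cdot\vec e$,
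${\cal J}:=\vec\xi\cdot\vec\jmath$, then the time averages
$\LA(\vec\xi\cdot\vec r\,)^l\RA$ for $l=2,3,4$ are
\[\tfrac12(5{\cal E}^2-{\cal J}^2),\quad-\tfrac58(7{\cal E}^3-3{\cal EJ}^2),\quad
\tfrac38(21{\cal E}^4-14{\cal E}^2{\cal J}^2+{\cal J}^4).\]
Such powers span the harmonic polynomials of degree $l$.
\end{itemize}
In particular, with $\Theta:=j_z$ and $e:=|\vec e\,|$,
\[F:=-2\LA Y_2\RA=3\Theta^2-1+6e^2-15e_z^2.\]
This is the Hamiltonian of Lidov and Kozai \cite{Li,Ko}. It commutes with $\Theta$,
whose conjugate angle is the node $\Omega$. For widely separated orbits the leading
term of $V_j$, averaged over $\ell_{j-1}$ and $\ell_j$, is a constant times
\begin{equation}\label{q1}
L_{j-1}^4L_j^{-3}C_j^{-3}\,F,
\end{equation}
with $F$ evaluated on the ellipse of $\vec r_{j-1}$. A further average over
$\varpi_{j-1}$ gives a constant times
\begin{equation}\label{q2}
L_{j-1}^2(5L_{j-1}^2-3C_{j-1}^2)\,L_j^{-3}C_j^{-3}\,\big(3\Theta_j^2/C_{j-1}^2-1\big).
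\end{equation}

The flow of $F$ is given by
\[\dot{\sf j}=6i\Theta{\sf j}-30ie_z{\sf e},\qquad
\dot{\sf e}=-6i\Theta{\sf e}-18ie_z{\sf j},\qquad
\dot e_z=12\,{\rm Im}(\bar{\sf e}\,{\sf j}).\]
For $\Theta^2<3/5$ the circles $e=0$ have the homoclinic orbits
\begin{equation}\label{hom}
e=\frac b{\cosh\lambda t},\quad e_z=\sqrt{\tfrac25}\,e,\quad
{\sf e}=\sqrt{\tfrac35}\,e\exp(6i\Theta t),\quad{\sf j}=-X\exp(6i\Theta t),
\end{equation}
where
\[X:=\theta+ib\tanh\lambda t,\quad\theta:=\sqrt{\tfrac23}\,\Theta,\quad
b:=\sqrt{1-\tfrac52\theta^2},\quad\lambda:=6\sqrt6\,b.\]
On $\cS$ they are regular also for $\Theta=0$.

Near the circle $e=\Theta=0$, Moser's normal form at a saddle \cite{Mo} gives analytic
canonical coordinates $(u_+,u_-)$, $(\varphi,\Theta)$ with
\[F=g(a,\Theta),\qquad a:=u_+u_-,\qquad g(0,\Theta)=3\Theta^2-1,\qquad g_a\neq0.\]
The function $g$ is even in $\Theta$, so $\mu:=g_\Theta/|g_a|$ is $\Theta$ times a
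positive analytic function. We choose signs so that the quadrant $u_\pm>0$ lies inside
the loop (\ref{hom}). Then a small rectangle
$\cU=\{0<a<a_*,\ 0<\Theta<\Theta_*\}$ parametrizes invariant tori, on which
$e\neq0$ and $|{\sf j}|\geq\theta$. Let $(\phi,J)$, $(\psi,\Theta)$ be angle--action
coordinates for them. Splitting an orbit into its parts near and away from the saddle,
one gets for the period $T=2\pi/\pa_JF$ and the rotation number
$\rho:=\pa_\Theta F/\pa_JF$
\begin{equation}\label{rho}
T=|g_a|^{-1}\log(1/a)+T_0,\qquad2\pi\rho=\mu\log(1/a)+\Delta_0,
\end{equation}
with $T_0,\Delta_0$ analytic near $(a,\Theta)=(0,0)$.

\begin{proposition}\label{prop:kozai}
\begin{enumerate}
\item
There is a $\rho_*$ such that for $\rho_0>\rho_*$ the set
$\Gamma_{\rho_0}:=\{\rho=\rho_0\}\subset\cU$ is the graph of an analytic function
$a(\Theta)$ on $(0,\Theta_*)$, with $\log(1/a)\asymp1/\Theta$. On it $\pa_a\rho\neq0$,
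and $d\rho\wedge dF\neq0$ for small $\Theta$.
\item
For small $a$ the Hessians of $F(J,\Theta)$ and of $(J,\Theta,C)\mapsto C^{-3}F(J,\Theta)$
are nondegenerate.
\end{enumerate}
\end{proposition}
\Proof
{\bf 1)} By (\ref{rho}), $\rho$ is large only if $\Theta\log(1/a)$ is. Then the term
$-\mu/a$ dominates $2\pi\pa_a\rho$. Along $\Gamma_{\rho_0}$ it grows faster than any
power of $1/\Theta$, whereas $\pa_\Theta\rho=O(1/\Theta)$.
\step2
In the coordinate $\tau:=1/\log(1/a)$ the functions
\[\pa_JF=2\pi|g_a|\tau+O(\tau^2),\quad\pa_\Theta F=6\Theta+O(\tau),\quad
F=3\Theta^2-1+O(\tau^2)\]
are smooth up to $\tau=0$. There the Jacobians of the two gradient maps are nonzero
multiples of $6$ and of $72(3\Theta^2-1)-324\Theta^2<0$.
\hfill$\Box$

\section{Analyticity Properties of Resonant Tori}

In this section $c$ stands for constants depending only on $n$. We write
$\|\cdot\|_j$ for the norm of $C^j(\bT^n)$ and set $\nu:=8n+3$.

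\begin{definition}
Let $Q\geq2$, and let $\cB\subset\bC^n$ be a ball with real centre and radius
$\varrho\geq1/Q$. A real-analytic Hamiltonian $H=h(y)+R(x,y)$, $x\in\bT^n$, is of
{\em type $(Q,\eta)$ over} $\cB$ if there is a holomorphic map $y:\cB\to\bC^n$, real on
real points, with $\nabla h(y(\omega))=\omega$, and if on the set
$|{\rm Im}\,x|<1/Q$, ${\rm dist}(y,y(\cB))<1/Q$ both $h$ and $R$ are holomorphic with
\[|h|\leq Q,\qquad\|(D^2h)^{-1}\|\leq Q,\qquad|R|\leq\eta.\]
\end{definition}
Consider maps $K(\vt)=(\vt+K^x(\vt),K^y(\vt))$ with $K^x,K^y:\bT^n\to\bC^n$, and put
$\sU:={\rm Id}+DK^x$, $\sV:=DK^y$, $\pa_\omega:=\omega\cdot\pa_\vt$. We call $K$ a
{\em torus of frequency} $\omega\in\cB$ if
\[\cF(K):=\pa_\omega K-X_H\circ K=0\quad\mbox{and}\quad
\cG(K):=\sU^\top\sV-\sV^\top\sU=0,\]
that is, if it is invariant with linear flow and Lagrangian. For $R=0$ this holds for
$K_0(\vt):=(\vt,y(\omega))$.

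The KAM theorem (\cite{P2}, Thm.~A, applied on an action radius $\sqrt\eta$) will be
used in this form. Given $\beta$, let $\eta$ be below a suitable negative power of $Q$.
Then each real $\omega\in\frac12\cB$ with $|l\cdot\omega|\geq Q^{-1}|l|^{-n-1}$ for all
$l\in\bZ^n\setminus\{0\}$ has a real-analytic torus with
$\|K-K_0\|_{4\nu}\leq Q^{-\beta-1}$. A set of such frequencies of positive measure
gives a union of tori of positive measure.

Now let $k\in\bZ^n$ be primitive and
\[\cD_k(Q):=\big\{\omega\in\bC^n\ \big|\ k\cdot\omega=0,\ \
|l\cdot\omega|\geq Q^{-1}|l|^{-3n}\mbox{ for }l\in\bZ^n\setminus\bZ k\big\}.\]
Let $\Pi$ be the projection onto the Fourier modes in $\bZ k$. Being the average over a
subtorus, it has norm one in all norms used below.

\begin{definition}
A frequency $\omega\in\cD_k(2Q)\cap\cB$ is {\em intact} if it has a torus with
$\Pi K^x=0$ and $\|K-K_0\|_{4\nu}\leq Q^{-\beta}$.
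\end{definition}

\begin{proposition}\label{prop:01}
There are $\beta,\beta'$ depending only on $n$ such that for every $H$ of type
$(Q,\eta)$ with $\eta\leq Q^{-\beta'}$ and every $k$ the following holds.
\begin{enumerate}
\item
The torus of an intact frequency is unique, is real if $\omega$ is real, and satisfies
$\|K-K_0\|_0\leq Q^c\eta$.
\item
Let $\cD:=\cD_k(Q)\cap\frac1{10}\cB\cap\bR^n$. If a subset of $\cD$ of positive
$(n-1)$--dimensional measure consists of intact frequencies, then all $\omega\in\cD$
are intact, with $\|K-K_0\|_{4\nu}\leq Q^{-\beta-1}$.
\end{enumerate}
\end{proposition}
\Proof
{\bf 1)} We first construct a left inverse of the linearized equation. Let $\Pi K^x=0$
and let $K$ be $Q^{-\beta}$--close to $K_0$ in $C^{4\nu}$. Put
\[\sB:=\begin{pmatrix}\sU&0\\ \sV&\sU^{-\top}\end{pmatrix},\qquad
\sT:=\sU^{-1}(H_{yy}\circ K)\,\sU^{-\top}.\]
For large $\beta,\beta'$ the matrix $\Pi\sT$ is so close to $D^2h(y(\omega))$ that its
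inverse has norm $\leq2Q$. If $K$ is a torus, then $\sB$ is symplectic and
$D\cF(K)$ annihilates its first $n$ columns. Hence
\begin{equation}\label{red}
D\cF(K)\,\sB\xi=\sB\,(\pa_\omega\xi_1-\sT\xi_2,\ \pa_\omega\xi_2).
\end{equation}
Let $\pa_\omega^{-1}$ invert $\pa_\omega$ on $\ker\Pi$ and vanish on the range of $\Pi$.
It loses $4n+1$ derivatives and has norm $\leq cQ$. For any $K$ as above, torus or not,
we define $\cL(K)\,\sB\zeta:=\sB\xi$ by
\begin{align*}
\xi_2&:=\pa_\omega^{-1}\zeta_2-(\Pi\sT)^{-1}\Pi(\zeta_1+\sT\pa_\omega^{-1}\zeta_2),\\
\xi_1&:=\tilde\xi-\Pi(\sU\tilde\xi),\qquad
\tilde\xi:=\pa_\omega^{-1}(\zeta_1+\sT\xi_2).
\end{align*}
As $\Pi\sU={\rm Id}$, we have $\Pi(\sU\xi_1)=0$. So the Newton map
\[\cN K:=K-\cL(K)\cF(K)\]
preserves the condition $\Pi K^x=0$. Inserting (\ref{red}) shows that at a torus $K_*$
one has $\cL(K_*)D\cF(K_*)\Delta=\Delta$ whenever $\Pi\Delta^x=0$.

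\step2
Let $K_*$ be the torus of an intact frequency and $\Delta:=K-K_*$. Then
\[\cN K-K_*=\big(\cL(K_*)-\cL(K)\big)D\cF(K_*)\Delta
-\cL(K)\big(\cF(K)-D\cF(K_*)\Delta\big),\]
and the right side has $C^0$--norm $\leq Q^c\|\Delta\|_\nu^2$. Since
$\|\Delta\|_\nu\leq c\|\Delta\|_0^{3/4}\|\Delta\|_{4\nu}^{1/4}$, we can fix $\beta$ so
that
\begin{equation}\label{newton}
\|\cN K-K_*\|_0\leq\|K-K_*\|_0^{3/2}.
\end{equation}
Tori are fixed points of $\cN$. This gives uniqueness, and reality follows by complex
conjugation. Taking $K=K_0$ and using $\|\cN K_0-K_0\|_0\leq Q^c\eta$, we obtain
Assertion~1.

\step3
Let $\omega(z):=\omega_1+z\omega'$. Call $z\in\bC$ {\em good} if $\omega(z)$ is intact
with $\|K-K_0\|_{4\nu+1}\leq Q^{-\beta-1}$. We claim:

{\sl Let $\cO\subset\bC$ be bounded and open with
$\omega(\bar\cO)\subset\cD_k(2Q)\cap\cB$, let $\omega(z)$ be intact on a compact set
$\cA\subset\pa\cO$, and let $u:\cO\to(0,1)$ be harmonic with boundary values $0$ on
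$\pa\cO\setminus\cA$. Then every $z$ with $u(z)>1/2$ is good.}

To prove this we iterate $K_{j+1}:=\cN K_j$ for all $z$ at once. Put
\[\kappa_j:=\frac1{20(j+1)^2},\quad\cO_j:=\{u>\kappa_0+\ldots+\kappa_j\},\quad
s_0:=\frac1{2Q},\quad s_{j+1}:=s_j-\frac{3\kappa_j}Q.\]
Then $\cO_j\supset\{u>1/2\}$ and $s_j>1/(4Q)$. Assume inductively that $K_0,\ldots,K_j$
are continuous on $\bar\cO_j\times\{|{\rm Im}\,\vt|<s_j\}$ and holomorphic inside, and
that all $K_i-K_0$ and their $\vt$--derivatives are bounded there by $Q^{-\beta''}$. We
take $\beta''$ so large that Cauchy's estimate gives
$\|K_i-K_0\|_{4\nu+1}\leq Q^{-\beta-1}$.

Let $\Delta_j$ be any of the three functions $K_{j+1}-K_j$, $\cF(K_j)$, $\cG(K_j)$. The
formulas of Step 1 show that $\Delta_j$ is again continuous and holomorphic, with the
crude bound $(Q/\kappa_j)^c$ on the strip of width $s_j-\kappa_j/Q$. For
$z\in\cA\cap\bar\cO_j$ and real $\vt$, (\ref{newton}) and interpolation give the much
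better bound
\[|\Delta_j|\leq Q^c\eta_j,\qquad\eta_j:=\eta^{(3/2)^j/4}.\]
The boundary of $\cO_j$ consists of points of $\cA$ and of a level set of $u$. So for
real $\vt$ the maximum principle, applied to the subharmonic function
\[\log|\Delta_j|-(u-\kappa_0-\ldots-\kappa_j)\log\eta_j,\]
gives $|\Delta_j|\leq(Q/\kappa_j)^c\eta_j^{\kappa_{j+1}}$ on $\bar\cO_{j+1}$. By the
three-lines theorem in $\vt$ and Cauchy's estimate,
\[|\Delta_j|+|\pa_\vt\Delta_j|\leq(Q/\kappa_j)^c\,\eta_j^{\kappa_j\kappa_{j+1}}
\qquad(z\in\bar\cO_{j+1},\ |{\rm Im}\,\vt|<s_{j+1}).\]
For large $\beta'$ the sum of the right sides over all $j$ is below $Q^{-\beta''}$. Thus
the induction continues, and the $K_j$ converge to a torus. This proves the claim.

\step4
Let $\omega_1\in\cD$. Using polar coordinates around $\omega_1$ we find a real unit
vector $\omega'\perp k$ and a compact set $\cA\subset[-\varrho/5,\varrho/5]$ of
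positive length on which $\omega(z)$ is an intact element of $\cD$. The set
\[\cO:=\big\{z\ \big|\ {\rm dist}({\rm Re}\,z,\cA\cup\{0\})<{\rm Im}\,z<\varrho/4\big\}\]
is a Jordan domain with rectifiable boundary. If $z\in\bar\cO$ and $z_0\in\cA\cup\{0\}$
is nearest to ${\rm Re}\,z$, then $|l\cdot\omega(z)|\geq|l\cdot\omega(z_0)|/\sqrt2$ for
all $l$. Hence $\omega(\bar\cO)\subset\cD_k(2Q)\cap\cB$.

By the theorem of F.\ and M.\ Riesz the harmonic measure $u$ of $\cA$ is not zero, so
$\sup u=1$. Step 3 yields a disc of good points. Next, if a closed disc of radius $s$
is good and the concentric one of radius $4s$ lies in $\cO$, Step 3 applied to the
annulus between them shows that the disc of radius $3s/2$ is good. So every interior
point $z$ of the good set is the centre of a good disc of radius
${\rm dist}(z,\pa\cO)/4$. Being connected, all of $\cO$ is good. Letting $z\to0$ and
using the Arzel\`a--Ascoli theorem we obtain Assertion~2.
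\hfill$\Box$

\section{The Secular Hamiltonian and its Poles}

We number the bodies so that $m_0\geq m_1\geq\ldots$, and choose weights $w_1:=0$ and
\[w_2:=1\quad(N=3),\qquad
w_j:=20^{j-1}\ \ (2\leq j\leq N-2),\quad w_{N-1}:=\tfrac85w_{N-2}\quad(N\geq4).\]
The role of a small parameter is played by the phase space function
\[\vep:=L_{N-1}^{-1/w_{N-1}}.\]
The {\em scaled actions} $\vep^{w_j}L_j$, $\vep^{w_j}C_j$, $\vep^{w_{j-1}}\Theta_j$ are
kept of size one, and {\em order} means the exponent of $\vep$. Thus $V_j$ has order
$6w_j-4w_{j-1}$. We abbreviate $w:=w_{N-2}$, $v:=w_{N-1}-w$, and $\sigma:=2w+6v$ for
the order of $V_{N-1}$. For $N\geq4$ we have $v=0.6w$ and $w':=w_{N-3}\leq w/20$. These
weights make the Lidov--Kozai motion of the second largest ellipse slower than all
other motions, except for the overall rotation.

With $\tilde L:=L_{N-2}+\Theta_{N-2}$ we regard
\[(\ell_{N-2},\tilde L),\qquad(\varpi_{N-2},C_{N-2}),\qquad(\Omega_{N-1},\Theta_{N-1})\]
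as the Delaunay elements of a point on an auxiliary ellipse $(\vec\jmath,\vec e\,)\in\cS$.
For $N\geq4$ the angle conjugate to $\Theta_{N-2}$ then becomes
$\Omega_{N-2}-\ell_{N-2}$. As $\tilde L-C_{N-2}=L_{N-2}-G_{N-2}$, the positions
(\ref{pos}) are analytic wherever ${\sf j}\neq0$, including $e=0$. These three pairs,
together with $\ell_{N-1},L_{N-1},C_{N-1}$, are the {\em outer variables}.

For $N\geq4$ we also use the coordinates $(\phi,J)$, $(\psi,\Theta)$ of Sect.~2 for the
innermost ellipse, in place of $(\gamma_1,G_1)$, $(\Omega_2,\Theta_2)$. We call these
two angles the {\em inner pair} and count them in level 2.

The {\em fast actions} are $L_{N-1}$ and all actions of the levels $\leq N-2$ except
$C_{N-2}$. They generate an action of the {\em fast torus} $\bT^{n-3}$. The scaled fast
actions and the scaled $C_{N-1}$ are the {\em parameters}. They vary near a base point
at which $0<C_j/L_j<1$ and $0<\Theta_j/C_{j-1}<1/2$, as far as these ratios are
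parameters. The actions of the inner pair are chosen in the region of
Prop.~\ref{prop:kozai}.2, with irrational $\rho$.

Let $\cR$ be the ring of formal power series in $\vep$ whose coefficients
\begin{itemize}
\item
are analytic for ${\sf j}\neq0$ and for parameters near the base point,
\item
are trigonometric polynomials in $\Omega:=\Omega_{N-1}$ and in the inner $\psi$,
\item
are holomorphic and bounded by $c|{\sf j}|^{-c}$ within distance $|{\sf j}|^c/c$ of
each real point.
\end{itemize}
The neighbourhood and $c$ may depend on the coefficient. By (\ref{H}) and (\ref{pos}),
$H\in\cR$; note that the derivative in Kepler's equation is at least
$1-e\geq|\vec\jmath\,|^2/2$. Poisson brackets preserve $\cR$ and do not lower orders.

\begin{proposition}\label{prop:sec}
There is a formal canonical transformation $\Psi$, generated by functions in $\vep\cR$,
such that $H\circ\Psi$ is invariant under the fast torus. For fixed parameters it
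equals, up to an additive and a multiplicative constant,
\[\cH=F+\sum_{i\geq1}\vep^iF_i\qquad\mbox{on }\cS\cap\{{\sf j}\neq0\}.\]
There is a $d$ such that $F_1,\ldots,F_{d-1}$ do not depend on $\Omega$ and
\begin{equation}\label{mel}
\max_\Omega|\cM(\Theta,\Omega)|\geq{\rm const}\cdot\Theta^2>0\quad\mbox{for small }
\Theta>0,\qquad\cM:=\int_{-\infty}^\infty\pa_\Omega F_d\,dt.
\end{equation}
The integral is taken, in Abel's sense, along the orbit (\ref{hom}) rotated by $\Omega$.
\end{proposition}
\Proof
{\bf 1)} Suppose that the frequencies of a function $h$ of the actions have pairwise
different orders and nonzero leading coefficients, except that those of the inner pair
have the same order. Then $\{h,\cdot\}$ is invertible on the functions in $\cR$ with
zero mean over the fastest $m$ angles, and its inverse lowers orders by at most the
order of the slowest of these.

To see this, split a function according to the fastest angle on which it depends. On
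each piece $\{h,\cdot\}$ is a power of $\vep$ times $\omega^0\pa+O(\vep)$, with $\pa$
the derivative in that angle, and a Neumann series applies. For the inner pair the
divisors are proportional to $l_1+l_2\rho$ with bounded $l_2$, so they stay away from
zero near the base point.

\step2
For $N\geq4$ we normalize the levels $j=2,\ldots,N-2$ in turn. Level $j$ will
contribute a function of the actions of the levels $\leq j$, with leading term
(\ref{q1}) for $j=2$ and (\ref{q2}) for $j\geq3$. So the frequencies of $\ell_j$,
of $\Omega_j$ (or the inner pair), and of $\varpi_j$ will have the orders
\[3w_j\ <\ 6w_j-3w_{j-1}\ <\ 7w_j-4w_{j-1},\]
and Step 1 applies.

For $j=2$ we average over $\ell_1$ and $\ell_2$. The leading term (\ref{q1}) is then a
function of the actions, so the inner pair is removed by generating functions of
positive order.

For $j\geq3$ we average over $\ell_j$ and the angles of the lower levels, with
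generating functions of order $\geq3w_j-4w_{j-1}$. The earlier transformations do not
involve $\ell_j$ or $\Omega_j$. So by (A) the result depends on $\Omega_j$ only at
relative order $2(w_j-w_{j-1})$. This dependence is removed by generating functions of
order $\geq2w_j-3w_{j-1}>0$.

In this way the Hamiltonian of the first $N-1$ bodies becomes a function $h_{\rm in}$
of their actions.

\step3
Still for $N\geq4$, the first $N-2$ bodies affect $V_{N-1}$ only at relative order
$w-w'$, by (\ref{H}) and (\ref{pos}). That is,
\begin{equation}\label{W}
V_{N-1}=\vep^\sigma(W_0+\vep^{w-w'}W_1),\qquad W_0,W_1\in\cR,
\end{equation}
with $W_0$ depending only on the outer variables. Every bracket with $W_0$ carries a
factor $\vep^w$, so Step 2 preserves the form (\ref{W}).

Now average over the fast torus. The only fast angles in $W_0$ are $\ell_{N-2}$ and
$\ell_{N-1}$, with frequencies of order $3w$ and $4.8w$. The slowest fast frequency has
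order $6w-3w'$, and $\sigma=5.6w$. So the generating functions have order $\geq v$. The
result is again of the form (\ref{W}). It differs from the plain average at relative
order $\geq v+w-w'>2v$. The latter also holds for $N=3$, where $v=1$ and the generating
functions have order $\geq3$.

On $\cS$ the function $h_{\rm in}$ does not depend on $\Omega$, and is constant below
order $6w-4w'>\sigma$. So by (A), $\cH$ begins with $F$, and the first term that can
depend on $\Omega$ is the octupole, at order $2v$. It is a multiple of
${\rm Re}\LA Y_3\RA$, and its coefficient vanishes only if
$m_0+\ldots+m_{N-3}=m_{N-2}$. By (B),
\[\LA Y_3\RA=\tfrac58\big({\sf e}\,(8e^2-1-35e_z^2+5\Theta^2)+10\,\Theta e_z{\sf j}\big).\]
On (\ref{hom}) with $\Theta=0$ this is $-\frac58{\sf e}(1+6e^2)<0$. So the integral is
not zero for small $\Theta$, and (\ref{mel}) holds with $d=2v$.

\step4
By our numbering, only the case $N=3$, $m_0=m_1$ is left. Then $H_2+V_2$ describes two
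equal centres at $\pm\vec s$, where $\vec s:=\vec r_1/2$, and the odd multipoles vanish.
In the frame of the outer ellipse we put
\[Z_0:=\LA Y_2(\vec s\,)\RA,\quad Z_1:=\LA s_z{\sf s}\RA,\quad Z_2:=\LA{\sf s}^2\RA,\quad
Z_4:=\LA Y_4(\vec s\,)\RA.\]
We average first over $\ell_1$ and then over $\ell_2$, on the product of the two Kepler
phase spaces. Below relative order 6 this gives the averaged terms $l=2$ and $l=4$,
and half the averaged bracket of the quadrupole with its generating function. Both
entries of this bracket are linear in $Z_0,Z_2,\bar Z_2$, with coefficients depending
on $\ell_2,L_2,G_2$.

The bracket is the sum of an inner one, of relative order 3, and an outer one, of
relative order 4. The $\Omega$--dependent part of the inner one has the form
${\rm Re}(c\{Z_0,Z_2\}_{\rm inner})$. The averaged quadrupole being a multiple of $Z_0$,
this part is cancelled by a further transformation with a generating function
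${\rm Re}(c'Z_2)$ (compare \cite{Tr}). That adds one more outer bracket. The outer
brackets are quadratic forms in the inner quadrupole tensor. Hence $F_1,F_2,F_3$ do not
depend on $\Omega$, and the harmonic $e^{2i\Omega}$ of $F_4$ is a nonzero multiple of
\begin{equation}\label{hex}
Z_4+b_1Z_0Z_2+b_2Z_1^2,
\end{equation}
with $b_1,b_2\in\bC$ depending only on the parameters.

A relation between $b_1$ and $b_2$ comes from Euler's integral, as in satellite theory
\cite{Vi}. For {\em fixed} $\vec s$ the same formulas, without inner brackets and inner
averages, give a normal form $H_2+|\vec s\,|^2A_1+|\vec s\,|^4A_2$ of the two-centre
problem. In it Euler's integral is $G_2^2+|\vec s\,|^2B_1+\ldots$, so that
\[2G_2\,\pa_{\gamma_2}A_2=\pa_{G_2}A_1\cdot\pa_{\gamma_2}B_1.\]
Here $A_1$ is proportional to $G_2^{-3}(3s_z^2/|\vec s\,|^2-1)$, and the axial momentum
$G_2s_z/|\vec s\,|$ is held fixed. So $\pa_{G_2}A_1$, and with it (\ref{hex}), vanishes
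for $s_z^2=|\vec s\,|^2/5$. This means $\frac25-\frac25b_1+\frac15b_2=0$, or
\begin{equation}\label{b}
b_2=2b_1-2.
\end{equation}

We evaluate (\ref{hex}) on (\ref{hom}) by (B), scaling the semi-major axis of $\vec s$
to $1$ and omitting the common factor $\exp(12i\Theta t)$:
\begin{align*}
Z_4&=\tfrac38\Big(\tfrac{532}{25}e^4-\tfrac{16}5e^2X^2+\tfrac{196}5\theta e^2X
+(\tfrac{21}2\theta^2-1)(X^2-\tfrac75e^2)\Big),\\
Z_0Z_2&=\tfrac14(1-\tfrac92\theta^2)(3e^2-X^2),\qquad Z_1^2=\tfrac38(2e^2+\theta X)^2.
\end{align*}
These are polynomials in $X$, since $e^2=X^2-2\theta X+1-\frac32\theta^2$. For a
polynomial $P$ write $\int P(X)\exp(12i\Theta t)\,dt=\kappa\,\Lambda P$ with
\[\kappa:=-\frac{\pi b\,\theta}{\lambda\sinh(6\pi\Theta/\lambda)}.\]
Then $\Lambda1=0$, $\Lambda X=1/\theta$, and $\kappa$ has a nonzero limit as
$\Theta\to0$. From $\dot X=6\sqrt6\,ie^2$ we get $\Lambda(e^2P'+\theta P)=0$, and so
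successively
\[\Lambda e^2=-1,\quad\Lambda X^2=1,\quad\Lambda(e^2X)=-\tfrac\theta2,\quad
\Lambda(e^2X^2)=\tfrac13-\theta^2,\quad\Lambda e^4=\tfrac32\theta^2-\tfrac23.\]
Therefore
\[\Lambda Z_4=-\tfrac{331}{50}+\tfrac{1527}{100}\theta^2,\quad
\Lambda(Z_0Z_2)=-1+\tfrac92\theta^2,\quad\Lambda Z_1^2=-1+\tfrac{15}8\theta^2.\]
By (\ref{b}), $\Lambda$ maps (\ref{hex}) to
\[-\big(\tfrac{231}{50}+3b_1\big)+\big(\tfrac{288}{25}+\tfrac{33}4b_1\big)\theta^2.\]
The two coefficients have no common zero $b_1$. So (\ref{mel}) holds with $d=4$.
\hfill$\Box$\\

From now on $(\phi,J)$, $(\psi,\Theta)$ and $\rho$ refer to the auxiliary ellipse. On
$\bT^2\times\cU$ we normalize $\cH$ by the flows of $\vep\chi_1,\vep^2\chi_2,\ldots$ If
$R_i$ is the coefficient of $\vep^i$ after $i-1$ steps, then $\chi_i$ is the solution
with zero mean of
\begin{equation}\label{chi}
\pa_JF\cdot(\pa_\phi+\rho\,\pa_\psi)\chi_i=R_i-\LA R_i\RA_{\bT^2}.
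\end{equation}
Each $\chi_i$ is a trigonometric polynomial in $\psi$. So it is analytic apart from
poles on a locally finite family of curves of rational $\rho$.

\begin{proposition}\label{prop:pole}
Let $p/q>\rho_*$ be in lowest terms, with $q$ larger than the degree of $F_d$ in
$\Omega$. Then one of $\chi_1,\ldots,\chi_{dq}$ has a pole along $\Gamma_{p/q}$.
\end{proposition}
\Proof
Assume the contrary. We compute modulo $\vep^{dq+1}$, and let
$(a_0,\Theta_0)\in\Gamma_{p/q}$ with $\Theta_0\to0$. We write $\tilde O(x)$ for a bound
${\rm const}\cdot\Theta_0^{-{\rm const}}|x|$, the constants depending on $p$ and $q$.
By Prop.~\ref{prop:kozai}, $a_0$ is smaller than every power of $\Theta_0$.

\step1
Near the saddle we transform $\cH$ into a function $g_\vep(a,\Theta)$. The divisor of
the monomial $u_+^iu_-^je^{{\rm i}m\varphi}$ is $\pm(i-j)g_a+{\rm i}mg_\Theta$, and $m$ is
bounded. For small $\Theta$ it stays away from zero if $i\neq j$, and is of size
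$\Theta$ if $i=j$, $m\neq0$. So the transformation exists on a fixed bidisc, with
coefficients $\tilde O(1)$. Below order $d$ it commutes with the rotations of $\varphi$.

On the level $\cH=g_\vep(a_0,\Theta_0)$ we take fixed sections across the incoming and
the outgoing separatrix, with coordinates $(a,\varphi)$. The passage near the saddle
preserves $a$ and adds to $\varphi$ the amount
\[\big(\mu_0+\tilde O(|\vep|+|a-a_0|)\big)\log({\rm const}/a),\qquad
\mu_0:=\mu(a_0,\Theta_0)\asymp\Theta_0.\]
The passage along the loop takes a bounded time, with $|{\sf j}|\geq\Theta_0/2$. So the
bounds in the definition of $\cR$ apply, and this passage is
\begin{align*}
a'&=a+\vep^d\,\frac{g_\Theta}{g_a}\,\cM(\Theta_0,\varphi+{\rm const})
+\tilde O\big(|\vep|^d(|\vep|+|a|+a_0)\big),\\
\varphi'&=\varphi+{\rm const}+\tilde O(|\vep|+|a|+a_0).
\end{align*}
Indeed, the terms independent of $\Omega$ preserve $\Theta$ and hence $a$. At order $d$
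the change of $\Theta$ is the integral of $-\pa_\Omega F_d$ between the sections, and
the local transformation supplies the two tails of the Abel integral.

\step2
Let $\bar m$ be the maximum of $|g_\Theta\cM/g_a|$. By (\ref{mel}),
$1/\bar m=\tilde O(1)$. We set
\[a=a_0\xi,\qquad\vep=(a_0/\bar m)^{1/d}\zeta,\qquad z:=\zeta^d,\qquad\delta:=2\pi p/q.\]
On a fixed complex neighbourhood of $\{\xi=1,\ \zeta=0,\ \varphi\in\bR\}$ the return map
$P$ is then, up to errors smaller than every power of $\Theta_0$,
\[\xi'=\xi+z\big(B(\varphi+\delta)-B(\varphi)\big),\qquad
\varphi'=\varphi+\delta-\mu_0\log\xi'.\]
Here the normalized Melnikov function is written as a difference. This is possible
since it has zero mean and degree $<q$. Along a subsequence $B$ converges to a real
trigonometric polynomial $B\neq0$ of zero mean and degree $<q$.

In the coordinates $\Xi:=\xi-zB(\varphi)$ and $\varphi$ we get
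\[\Xi'=\Xi+\mu_0zB'(\varphi+\delta)\log\xi'+O(\mu_0^2),\qquad
\xi'=\Xi+zB(\varphi+\delta).\]
Consequently, with $\omega_0(\xi):=\xi\log\xi-\xi$,
\begin{equation}\label{lim}
\frac{P^q-{\rm Id}}{\mu_0}\to(\pa_\varphi{\cal W},-\pa_\Xi{\cal W}),\qquad
{\cal W}:=\sum_{j=1}^q\omega_0\big(\Xi+zB(\varphi+j\delta)\big).
\end{equation}

\step3
By our assumption $\cH$ is integrable modulo $\vep^{dq+1}$ near the torus
$(a_0,\Theta_0)$. As $d\rho\wedge dF\neq0$, the chosen level contains a torus of
rotation number $p/q$. So $P^q$ has, modulo $\zeta^{dq+1}$, a curve of fixed points
$\Xi=1+O(\zeta)$ parametrized by $\varphi$.

For $\zeta=0$ the function $\pa_\Xi{\cal W}=q\log\Xi$ has a simple zero at $1$. So this
curve is determined by the second component of (\ref{lim}), and its Taylor coefficients
converge. In the limit $\pa_\varphi{\cal W}=O(\zeta^{dq+1})$ along a curve
$\Xi=1+O(\zeta)$. But
\[\pa_\varphi{\cal W}=\sum_{i\geq1}\frac{z^i}{i!}\,\omega_0^{(i)}(\Xi)\,S_i'(\varphi),
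\qquad S_i:=\sum_{j=1}^qB(\varphi+j\delta)^i,\]
where $S_1=0$ and $\omega_0^{(i)}(1)\neq0$ for $i\geq2$. By induction $S_1,\ldots,S_q$
are constant. By Newton's identities so is $\prod_jB(\varphi+j\delta)$. This is
impossible, because $B$ has a zero and does not vanish identically.
\hfill$\Box$

\section{Smooth Integrals of Motion for Three Bodies}

At nonnegative energy all orbits are unbounded, and integrals can be cut off as in
\cite{KT}. For commutativity we use the filling by Darboux balls described in \cite{Fo}.

\begin{theorem}\label{thm:pos}
For $N=3$, all masses and all $E\geq0$ the surface $\Sigma_E$ is smoothly integrable.
\end{theorem}
\Proof
Consider the part of $\Sigma_E$ with nonzero angular momentum, which is open and of full
measure. We continue its orbits through binary collisions by Levi-Civita's canonical
regularization. By Sundman's theorem they then exist for all times (\cite{SM},
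Chap.~1). The moment of inertia $I$ satisfies
\[\ddot I=4E+2U\geq{\rm const}\cdot I^{-1/2}>0,\]
so it has exactly one minimum on each orbit. Thus the collision-free points with
$\dot I=0$ form a symplectic cross-section of dimension $2n$. Every orbit meets it at
most once, and almost every orbit does meet it.

By Vitali's theorem the section is, up to a null set, a disjoint union of closed
Darboux balls $B_j=\{u_1+\ldots+u_n\leq r_j\}$, where $u_i=x_i^2+y_i^2$. The functions
\[f_{ij}:=u_i\exp\big(-1/(r_j-u_1-\ldots-u_n)\big)\qquad(i=1,\ldots,n)\]
commute, are independent almost everywhere on $B_j$, and are flat at its boundary. We
extend them as constants along the orbits through $B_j$, and by zero elsewhere.

On these orbits $I\to\infty$ uniformly as $|t|\to\infty$, by convexity and compactness.
So their union is closed in $\Sigma_E$, and $f_{ij}\in C^\infty(\Sigma_E)$. For
$c_j>0$ decreasing fast enough, the functions $f_i:=\sum_jc_jf_{ij}$ are smooth and have
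the required properties.
\hfill$\Box$

\section{Nonexistence of Smooth Integrals of Motion}

\begin{theorem}\label{thm:neg}
Let $N\geq3$, and let the masses be arbitrary positive numbers. There is a family of
invariant tori in $\{H<0\}$, whose union has positive measure, with the following
property. Any $n+1$ commuting smooth integrals, defined near one of these tori, have
dependent differentials at all of its points.

Consequently no $\Sigma_E$ with $E<0$ is smoothly integrable.
\end{theorem}
\Proof
The second statement follows from the first. The scaling
$(\vec q,\vec p\,)\mapsto(s^2\vec q,\vec p/s)$ extends integrals from $\Sigma_E$ to
$\{H<0\}$. Together with $H$ they would give $n+1$ commuting integrals that are
independent almost everywhere.

\step1
{\em Charts.} Let $\Phi_D$ be composed of $\Psi$, truncated after order $\sigma+D$, and
of the flows of $\tilde L\vep^i\chi_i$ for $i<D$. Away from the poles of these $\chi_i$,
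and for small $\vep$, it gives angle--action coordinates $(x,y)$ with
\begin{equation}\label{nf}
H\circ\Phi_D=h_D(y)+R,\qquad
R=\vep^{\sigma+D}\big(c_0R_D+O(\vep)\big).
\end{equation}
The factor $c_0\neq0$ depends on the parameters. The flows of the $\chi_i$ move the slow
variables by $O(\vep)$, and shift the fast angles by real-analytic functions of size
$O(\vep^{-w})$. So (\ref{nf}) holds on a complex neighbourhood of size $\vep^{w+1}$. For
$D'>D$ the map $\Phi_D^{-1}\circ\Phi_{D'}$ is $O(\vep^{D-c})$--close to the identity.
In this proof the exponents $c$ and $A$ do not depend on $D$.

We group the scaled actions into blocks: each $L_j$ by itself, the other parameters of
each level $2\leq j\leq N-2$, and $(J,\Theta_{N-1},C_{N-1})$. For large $D$ the
gradients of $h_D$ in these blocks have the pairwise different orders
\[2w_j,\qquad6w_j-4w_{j-1},\qquad\sigma.\]
Their leading terms are the gradients of $H_j$ and of (\ref{q1}) or (\ref{q2}). This
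follows from the proof of Prop.~\ref{prop:sec}, since the term $W_1$ of (\ref{W}) is of
higher order than all of them. At level $N-2$ the factor $C_{N-2}^{-3}$ is replaced by
its positive average over $(\phi,\psi)$, because the derivative of a normal form in a
parameter is the averaged derivative of the Hamiltonian.

Each leading term has a nondegenerate Hessian in its own block. For (\ref{q1}) this is
Prop.~\ref{prop:kozai}.2, if we keep $a$ small, and for (\ref{q2}) the same two
determinants occur. A mixed second derivative has at least the larger of the orders of
its two blocks. So after division of each row by its power of $\vep$, the scaled Hessian
tends to an invertible block triangular matrix. Thus
$\|(D^2h_D)^{-1}\|\leq\vep^{-c}$.

We can therefore fix $A\geq2$ with the following properties, for all large $D$ and small
$\vep=\vep(y)$. Over the ball $\cB(y)$ of radius $\vep^A$ around $\nabla h_D(y)$ the
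Hamiltonian (\ref{nf}) is of type $(Q,\eta)$ with
\[Q(y):=\vep^{-3A},\qquad\eta=\vep^D.\]
Moreover $\vep^A\leq|\omega_\phi|\leq1/2$ on this ball, and $y(\cB(y))$ has diameter
$\leq\vep$.

Now fix $D_0$ so large that the results of Sect.~3 apply with room to spare. Choose a
small box of scaled actions around the base point, free of poles of
$\chi_1,\ldots,\chi_{D_0-1}$, on which $a$ is small and $\rho>\rho_*$. In place of $J$ we
use as a coordinate of the box the frequency ratio
$\omega_\psi/\omega_\phi=\rho+O(\vep)$ of $h_{D_0}$. Let $\cY$ be the set of actions
over this box with $0<\vep\leq2\vep_0$, for a small $\vep_0$.

Let $y_0\in\cY$ lie over the centre of the box, with $\vep=\vep_0$. Our family consists
of the KAM tori with real frequencies $\omega_*\in\frac12\cB(y_0)$ satisfying
\begin{equation}\label{dio}
|l\cdot\omega_*|\geq\gamma|l|^{-n-1}\quad(l\neq0),\qquad\gamma:=\vep_0^{A+1},
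\end{equation}
taken for all values of the pair of coordinates omitted in Sect.~2. Their union has
positive measure, and $H<0$ on it.

\step2
{\em Nearby tori.} Assume that commuting integrals $f_0,\ldots,f_n$ are independent at
a point of such a torus ${\cal T}$. As the flow on ${\cal T}$ is minimal, they are
constant and independent on all of ${\cal T}$.

Their Hamiltonian vector fields are symplectically orthogonal to ${\cal T}$, and cannot
all be tangent to it. So after renumbering $\{f_0,\zeta\}\neq0$, where $\zeta$ is one of
the two omitted coordinates. This bracket is an integral, hence constant on ${\cal T}$.
Fixing $f_0$ and $\zeta$ defines an invariant graph over the $(x,y)$--space near
${\cal T}$, with the same symplectic form and the same Hamiltonian. On it
$f_1,\ldots,f_n$ are independent. They still commute, because they commute with $f_0$.

By the Liouville--Arnold theorem ${\cal T}$ lies in a smooth foliation by real
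Lagrangian tori $K_I$ with linear flow and frequencies $\omega(I)$. Write
$\pa_IK_I=\sB\xi$ at ${\cal T}$ and differentiate $\cF(K_I)=0$. By (\ref{red}), $\xi_2$
is constant and $\pa_I\omega=\LA\sT\RA\,\xi_2$. Both matrices on the right are
invertible. Hence all real $\omega$ near $\omega_*$ have tori, and these converge to
${\cal T}$ in $C^{4\nu}$ as $\omega\to\omega_*$.

If moreover $k\cdot\omega=0$, composition with the inverse of
$\vt\mapsto\vt+\Pi K^x(\vt)$ keeps the flow linear and achieves $\Pi K^x=0$. It changes
$\|K-K_0\|_{4\nu}$ by at most a factor independent of $k$. So there is a neighbourhood
of $\omega_*$, independent of $k$, in which all real elements of $\cD_k(Q)$ are intact.

\step3
{\em Choice of the resonance.} Let $p/q$ be a convergent of the continued fraction of
$\rho_1:=\omega_{*\psi}/\omega_{*\phi}$, and let $k$ have the entries $(-p,q)$ at
$(\phi,\psi)$ and zeros elsewhere. We show that the hyperplane $k^\perp$ contains many
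elements of $\cD_k(Q)$.

First let $l=(l_1,l_2)\notin\bZ k$ involve only $\phi$ and $\psi$. Then
$|l_1+l_2p/q|\geq1/q$. For $|l_2|>q$ this exceeds $1/|l|$. For $|l_2|\leq q$ it gives,
with $|\rho_1-p/q|<q^{-2}$,
\[|l_1+l_2p/q|\geq\tfrac12|l_1+l_2\rho_1|\geq\gamma|l|^{-n-1}.\]
So for all $y\in\cY$ and $\omega\in k^\perp\cap\cB(y)$
\[|l\cdot\omega|\geq\vep^A\gamma|l|^{-n-1}\geq Q(y)^{-1}|l|^{-3n}.\]

For every other $l\notin\bZ k$ the form $l\cdot\omega$ has a gradient of length $\geq1$
on $k^\perp$. It removes from a real ball of radius $s$ in $k^\perp$ at most the
proportion $c\,|l|^{-3n}/(Qs)$. This has two consequences.
\begin{itemize}
\item[(i)]
For $y$ in $\cY_k:=\{y\in\cY\mid k\cdot\nabla h_{D_0}(y)=0\}$ the set
$\cD(y):=\cD_k(Q(y))\cap\frac1{10}\cB(y)\cap\bR^n$ fills more than half of its ball in
$k^\perp$.
\item[(ii)]
Take a ball of radius $s$ in $k^\perp$ within distance $2s$ of $\omega_*$. By
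(\ref{dio}), the $l$ with $|l|\leq l_s:=(\gamma/4s)^{1/(n+2)}$ remove nothing from it.
The others remove a proportion $\leq c\,s^{-1}l_s^{-2n}$, which tends to zero with $s$.
\end{itemize}
We choose first $s$ small, and then $q$ so large that a ball as in (ii) exists and that
Prop.~\ref{prop:pole} applies. By Step 2, for some $y_1\in\cY_k$ the intact frequencies
fill a subset of $\cD(y_1)$ of positive measure.

\step4
{\em Continuation to infinity.} By Prop.~\ref{prop:01}.2 all of $\cD(y_1)$ is intact.
If $y,y'\in\cY_k$ are close, then $\cD(y)\cap\cD(y')$ has positive measure by (i). The
bound $Q(y)^{-\beta-1}$ is below the threshold $Q(y')^{-\beta}$. So by
Prop.~\ref{prop:01}.2 again, the property that all of $\cD(y)$ is intact is locally
constant in $y$.

The set $\cY_k$ is a coordinate slice of $\cY$ and hence connected. Thus $\cD(y)$ is
intact for all $y\in\cY_k$, however small $\vep(y)$ may be.

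\step5
{\em Contradiction.} Let $\chi_D$ be the first function in (\ref{chi}) which, as a
function of the parameters too, has a pole along $\Gamma_{p/q}$. It exists by
Prop.~\ref{prop:pole}. Then $R_D$ is analytic near $\Gamma_{p/q}$, and one of its
Fourier coefficients $R_{D,l}$ with $l\in\bZ k\setminus\{0\}$ does not vanish
identically there. As $\Gamma_{p/q}$ is a connected analytic curve, $R_{D,l}\neq0$ at
some interior point $s_*$ of our box with $\rho=p/q$. In particular $D\geq D_0$.

By Step 4 there are intact real frequencies $\omega$ with $\vep\to0$ whose scaled
actions tend to $s_*$. By Step 1 they remain intact in the chart $\Phi_D$, after the
reparametrization of Step 2. So by Prop.~\ref{prop:01}.1 their tori are real Lagrangian
graphs
\[y=y(\omega)+\bar y+\nabla S(x),\qquad|\bar y+\nabla S|\leq\vep^{D-c},\]
with $\bar y$ constant and $S$ periodic. On an invariant Lagrangian graph $H$ is
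constant. Thus by (\ref{nf})
\[\omega\cdot\nabla S(x)+R(x,y(\omega))={\rm const}+O(\vep^{2D-c}).\]
We take the $l$-th Fourier coefficient. Since $l\cdot\omega=0$, the first term drops
out, and
\[\vep^{\sigma+D}\big(c_0R_{D,l}(s_*)+o(1)\big)=O(\vep^{2D-c}).\]
Having chosen $D_0>\sigma+c$, we conclude that $R_{D,l}(s_*)=0$. This contradiction
proves the theorem.
\hfill$\Box$

\end{document}
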